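\documentclass[a4paper,oneside,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\remarks}{\bigbreak\noindent\textbf{Remarks and comments.}}
\newcommand{\rem}[1]{\medbreak\noindent{\bf #1.} }

\title{The Wulff crystal of the planar dilute Ising model has no facets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the quenched surface tension of the Ising ferromagnet on $\Z^2$ with bounded i.i.d.\ couplings is continuously differentiable at every positive temperature. Equivalently, its Wulff crystal is strictly convex. The argument is not perturbative, and it allows atoms and dilution. It also shows that the quenched decay rate of the two-point function of the dual model is differentiable in the direction.
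\end{abstract}

\section{Introduction}

The Wulff construction describes the shape of an equilibrium crystal in terms of the surface tension. The crystal has a facet exactly where the surface tension fails to be differentiable. The homogeneous Ising model on $\Z^2$ has no facets at positive temperature, as one sees from the exact solution \cite{ABSZ82} or from Ornstein--Zernike theory \cite{CIV03}. Neither tool is available for random couplings. Interfaces are then expected to be rough \cite{HH85}, but to our knowledge facets have not been ruled out.

Let $(J_e)$ be i.i.d.\ random variables with values in $[0,1]$, indexed by the edges of $\Z^2$, and let $\beta\in(0,\infty)$. The \emph{dilute Ising model} gives a spin configuration $\sigma$ the weight $\exp(\frac\beta2\sum_{e=xy}J_e\sigma_x\sigma_y)$. For a unit vector $\mathbf u$, consider the square of side $N$ centered at the origin with two sides parallel to $\mathbf u$. Let $Z^+_N$ be its partition function with plus boundary conditions. Let $Z_N^{\pm}$ be its partition function with boundary spins $+1$ on $\{x\cdot\mathbf u\ge0\}$ and $-1$ elsewhere. Wouts \cite{Wou09} proved that the \emph{quenched surface tension}
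$$\tau_\beta(\mathbf u):=\lim_{N\to\infty}-\tfrac1N\log (Z_N^\pm/Z_N^+)$$
exists in probability, is deterministic, and is positive above the slab percolation threshold. He also established the Wulff construction for this model. We extend $\tau_\beta$ to $\R^2$ by homogeneity. Up to scaling, the \emph{Wulff crystal} is
$$\mathcal W_\beta:=\{x\in\R^2:x\cdot\mathbf u\le\tau_\beta(\mathbf u)\text{ for all }\mathbf u\}.$$

\begin{theorem}\label{thm:wulff}
Assume that $J_e$ is not almost surely constant. For every $\beta\in(0,\infty)$, the function $\tau_\beta$ is continuously differentiable on $\R^2\setminus\{0\}$. In particular, $\mathcal W_\beta$ is strictly convex whenever $\tau_\beta\not\equiv0$.
\end{theorem}

The closest earlier results concern zero temperature, where the interface is a geodesic of first-passage percolation. Differentiability of the limit shape was obtained at the edge of the percolation cone in \cite{AD13}, and for continuous-space models in \cite{BD25}. Recently, the preprint \cite{Ope26} treated planar first-passage percolation with Gamma weights, and \cite{JRS26} adapted its argument to directed last-passage percolation with general weights. We do not use these results. In our setting the interface is undirected, and its weight is not a product over its edges.

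We work with the dual model. Identify the dual lattice with $\Z^2$ and give the edge dual to $e$ the weight $e^{-\beta J_e}$. This produces i.i.d.\ weights $\theta_e\in[e^{-\beta},1]$. For a finite set $S\subset\Z^2$ and $x,y\in S$, put
$$G_S(x,y):=\frac{\sum_{\partial F=\{x\}\Delta\{y\}}\prod_{e\in F}\theta_e}{\sum_{\partial F=\emptyset}\prod_{e\in F}\theta_e}.$$
Here $F$ runs over sets of edges with both endpoints in $S$, and $\partial F$ is the set of vertices of odd degree. Set $G_S(x,y)=0$ if $x$ or $y$ is not in $S$. This is the two-point function of the free Ising model on $S$ with couplings $\tanh^{-1}\theta_e$. By the Griffiths inequalities, $G_S$ is increasing in $S$ and in the weights, and
\begin{equation}\label{eq:griffiths}
1\ge G_S(x,x'')\ge G_S(x,x')G_S(x',x''),\qquad G_S(x,y)\ge e^{-\beta}\ \text{ if }x\sim y\text{ in }S.
\end{equation}
Let $G:=\sup_SG_S$. Then $T:=-\log G$ is a stationary pseudometric with $T(x,y)\le\beta|y-x|_1$. Kingman's theorem and this Lipschitz bound give a deterministic seminorm $\tau$ such that
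\begin{equation}\label{eq:shape}
T(0,x)=\tau(x)+o(|x|)\ \text{ a.s.},\qquad \max_{|x|,|y|\le r}|T(x,y)-\tau(y-x)|=o(r)\ \text{ in probability}.
\end{equation}
Theorem~\ref{thm:wulff} will follow by duality from the next statement.

\begin{theorem}\label{thm:main}
If $\theta_e$ is not almost surely constant, then $\tau$ is differentiable on $\R^2\setminus\{0\}$.
\end{theorem}

We argue by contradiction, and \emph{assume until the end of Section~\ref{sec:main} that $\tau$ is not differentiable at some $\xi\neq0$}. Then $\tau\not\equiv0$, so $\tau$ is a norm by the symmetries of $\Z^2$. Normalize $\tau(\xi)=1$. The linear forms $\ell\le\tau$ with $\ell(\xi)=1$ form a segment with distinct endpoints, which we write as $t+z$ and $t-z$. We use $(t,z)$ as coordinates on $\R^2$. Since $\tau$ is even,
\begin{equation}\label{eq:corner}
\tau(x)\ge |t(x)|+|z(x)|,\qquad t(\xi)=1,\qquad z(\xi)=0.
\end{equation}
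Put $\|x\|:=\max\{|t(x)|,|z(x)|\}$. Fix an integer $\kappa\ge1$ such that, for this norm,
\begin{itemize}
\item neighbors are at distance at most $\kappa$, and every point of $\R^2$ is within $\kappa$ of $\Z^2$;
\item any $x,y\in\Z^2$ are joined by a path of at most $\kappa\|y-x\|$ edges that stays within $\kappa$ of the segment $[x,y]$.
\end{itemize}
Define the \emph{excess}
$$D_S(x,y):=-\log G_S(x,y)-t(y-x),\qquad D^\pm_S(x,y):=D_S(x,y)\mp z(y-x).$$
These quantities are decreasing in $S$ and satisfy the triangle inequality. We drop the index when $S=\Z^2$.

For intervals $I=[s,s']$ and $Z$, the \emph{rectangle} $I\times Z$ is the set of vertices with $t\in I$ and $z\in Z$. Its \emph{length} is $|I|$ and its \emph{height} is $|Z|$. A \emph{crossing} of a set $S\cap\{t\in I\}$ is a pair $(x,y)$ of its vertices with $t(x)\le s+\kappa$ and $t(y)\ge s'-\kappa$.

The proof of Theorem~\ref{thm:main} rests on three propositions. The first says that a thin rectangle, however long, is unlikely to beat the asymptotic rate from one end to the other.

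\begin{proposition}[No gain from end to end]\label{prop:nogain}
Let $\alpha>0$ and $M\ge1$. Consider the event that a rectangle $R=[s,s']\times Z$ contains $x,y$ with
$$t(x)\le s+Mn,\qquad t(y)\ge s'-Mn,\qquad D_R(x,y)\le|z(y-x)|-\alpha n.$$
Its probability tends to $0$ as $n\to\infty$, uniformly over rectangles of height at most $Mn$.
\end{proposition}

A long rectangle may still contain a gain somewhere in its middle. Set $\eps:=1/64$ and $\eta:=\eps/40$. An interval $I$ with integer endpoints is a \emph{shortcut for $Z$} if $I\times Z$ has a crossing with
$$D_{I\times Z}(x,y)\le\tfrac12|z(y-x)|-\eps n.$$
Let $\pi_n(L)$ be the supremum, over $a\in\Z$ and intervals $Z$ of length $5n$, of the probability that $[a,a+L]$ contains a shortcut for $Z$. As long as shortcuts are rare, \eqref{eq:corner} makes transversal moves costly, and the asymptotic rate has to be nearly achieved inside thin rectangles.

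\begin{proposition}[Confinement]\label{prop:confine}
There exist $p_0,p_1>0$ such that the following holds for $n$ large. If $L\in[n,n^8]$ is an integer with $\pi_n(L)\le p_0$, then some rectangle $R$ of length $L$ and height $3n$ has, with probability at least $p_1$, a crossing with $D_R(x,y)\le\eta n$.
\end{proposition}

\begin{proposition}[Anti-concentration]\label{prop:anti}
There exists $C>0$ such that for every finite $S$, every $x,y\in S$ and every $h\ge4n\ge4$,
$$\P\big[\,|\log G_S(x,y)+h|\le n\,\big]\le C\,\frac{n\,\sqrt{|S|}\,\log|S|}{h}.$$
\end{proposition}

We will apply Proposition~\ref{prop:confine} with the largest possible $L$. If $L=n^8$, the three propositions are immediately incompatible. Otherwise shortcuts have a probability bounded from below. We then extend a shortcut on both sides by nearly optimal crossings, and contradict Proposition~\ref{prop:nogain}.

\paragraph{Notation} We write $\Lambda_r(x):=\{y\in\Z^2:\|y-x\|\le r\}$ and $\Lambda_r:=\Lambda_r(0)$. Positive constants $c,C$ may change from line to line and may depend on $\beta$, $\xi$ and the law of the weights. They never depend on $n$ or $L$ unless we say so.

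\paragraph{Organization} Sections~\ref{sec:nogain}--\ref{sec:anti} prove the three propositions. Section~\ref{sec:main} combines them, and Section~\ref{sec:dual} contains the duality argument. Each section ends with comments on the origin and the scope of its arguments.

\section{Proof of Proposition~\ref{prop:nogain}}\label{sec:nogain}

We compare $T$ with an additive function that is flat on large scales.

\begin{lemma}\label{lem:cocycle}
Let $\ell$ be $t+z$ or $t-z$. On an extension of the probability space there is a family $(B(x,y))_{x,y\in\Z^2}$, jointly stationary with the weights, such that
$$B(x,x')+B(x',x'')=B(x,x''),\qquad |B(x,y)|\le T(x,y),\qquad \E B(0,x)=\ell(x),$$
and $\E\max_{x\in\Lambda_r}|B(0,x)-\ell(x)|=o(r)$.
\end{lemma}

\begin{proof}
Put $f_s(x):=\inf\{T(x,y):\ell(y)\ge s\}$ and $F(s):=\E f_s(0)$. Then $\E f_s(x)=F(s-\ell(x))$, and $F(s)/s\to1$ as $s\to\infty$ by \eqref{eq:shape}. Choose $s$ uniformly in $[0,N]$, independently of the weights, and set $B_N(x,y):=f_s(x)-f_s(y)$. The laws of $(\theta,B_N)$ live on a compact space. Let $(\theta,B)$ be a subsequential limit.

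Additivity passes to the limit, and so do the closed conditions $|B(x,y)|\le-\log G_S(x,y)$ for finite $S$. A translation by $v$ changes the law of $(\theta,B_N)$ by at most $|\ell(v)|/N$ in total variation, so the limit is stationary. Moreover,
$$\E B_N(0,x)=\frac1N\int_0^N\big(F(s)-F(s-\ell(x))\big)\,ds\longrightarrow\ell(x).$$

By Birkhoff's theorem, $B(0,kx)/k$ converges almost surely to some $h(x)$, for each $x\in\Z^2$. Since $B$ is Lipschitz, $h(x)$ is invariant under all translations. It follows that $h$ is additive, hence a random linear form, and that $B(0,x)=h(x)+o(|x|)$ almost surely. We have $\E h=\ell$, and $h\le\tau$ by \eqref{eq:shape}. As $\E h(\xi)=\tau(\xi)$, we get $h(\xi)=1$ almost surely. Thus $h$ belongs to the segment $[t-z,t+z]$, and its mean is an endpoint of this segment. Therefore $h=\ell$ almost surely, and bounded convergence gives the last claim.
\end{proof}

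We turn to the proposition. It is enough to bound the probability $p$ of the event $\mathcal A$ in which the last condition is replaced by $D^+_R(x,y)\le-\alpha n$, since the other sign is treated in the same way. Take $B$ for $\ell=t+z$ and put $\widetilde B(x,y):=B(x,y)-\ell(y-x)$. Then $\widetilde B$ is additive and centered, and $\widetilde B\le D^+_S$ for every $S$.

Let $o,o'$ be vertices within $\kappa$ of the midpoints of the left and right sides of $R$. Let $v$ be a vertex within $\kappa$ of the point $(t,z)=(0,(M+1)n)$. The rectangles $R+kv$, $k\ge1$, are disjoint for $n$ large. Hence the first index $K$ for which the translate of $\mathcal A$ by $Kv$ occurs is geometric with parameter $p$. The corresponding vertices satisfy $x\in\Lambda_{CKn}(o)$ and $y\in\Lambda_{CKn}(o')$, where $C$ depends on $M$. Therefore
$$\widetilde B(o,o')\le-\alpha n+\Delta_K(o)+\Delta_K(o'),\qquad\text{where }\ \Delta_k(o):=\max_{x\in\Lambda_{Ckn}(o)}|\widetilde B(o,x)|.$$
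We have $\Delta_k\le C'kn$ deterministically. Taking expectations gives, for every $m$,
$$0\le-\alpha n+2\,\E\Delta_m(0)+2C'n\,\E[K\mathbf 1_{K>m}].$$
Suppose that $p\ge p_*>0$. Choose $m=m(p_*,\alpha,M)$ so that the last term is at most $\alpha n/2$. By Lemma~\ref{lem:cocycle}, $\E\Delta_m(0)=o(n)$. So $n$ is bounded in terms of $p_*$, $\alpha$ and $M$ only. \qed

\remarks
\rem1 The averaging in Lemma~\ref{lem:cocycle} is that of Damron and Hanson \cite{DH14}. The observation that an extreme slope is deterministic is also standard, see \cite{DH14,GRS17}.
\rem2 The length of $R$ plays no role, because $\widetilde B(o,o')$ is exactly centered. This is why we need no rate of convergence in \eqref{eq:shape}.

\section{Proof of Proposition~\ref{prop:confine}}\label{sec:confine}

Our substitute for cutting a geodesic is the Simon--Lieb inequality \cite{Lie80}. For finite sets $A\subset S$ and $x\in A$,
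\begin{equation}\label{eq:SL}\tag{SL}
G_S(x,y)\le G_A(x,y)+\sum_{u\in A,\ u'\in S\setminus A,\ u\sim u'}G_A(x,u)\,G_S(u',y).
\end{equation}
Lieb's statement holds on any finite ferromagnetic graph. It says that if a vertex set $V$ separates $x$ from $y$, then $\langle\sigma_x\sigma_y\rangle\le\sum_{v\in V}\langle\sigma_x\sigma_v\rangle_{\rm in}\langle\sigma_v\sigma_y\rangle$, where ``in'' is the system formed by $V$ and the side of $x$. To obtain \eqref{eq:SL}, first attach a pendant edge of weight $1$ to $y$ and regard its new endpoint as lying outside $A$. Then subdivide each edge $uu'$ leaving $A$ into two edges of weights $\theta_{uu'}$ and $1$, and let $V$ consist of the midpoints.

We begin with two consequences of \eqref{eq:SL}.

\begin{lemma}[Finite-size criterion]\label{lem:criterion}
There exists $c_1>0$ with the following property. Let $\ell$ be a linear form with $|\ell|\le\|\cdot\|$, and let $\lambda\in(0,1)$ and $b\ge2$ satisfy $c_1\lambda b\ge\log b$. Assume that with probability at least $1-c_1\lambda^8$,
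\begin{equation}\label{eq:good}
-\log G_{\Lambda_b}(x,y)\ge\ell(y-x)+\lambda b\quad\text{for all }x,y\in\Lambda_b\text{ with }\|y-x\|\ge b/2.
\end{equation}
Then there is $c=c(\lambda,b)>0$ such that $\P[T(0,y)\le\ell(y)+c\|y\|]\le e^{-c\|y\|}$ for $\|y\|$ large. In particular, $\tau\ge\ell+c\|\cdot\|$.
\end{lemma}

\begin{proof}
Tile $\Z^2$ by square cells of side $\lfloor c_2\lambda b\rfloor$. Here $c_2$, and then $c_1$, are small enough that a cell together with its neighboring vertices has diameter at most $\lambda b/10$. Mark a vertex $o_Q$ in each cell $Q$. Call $Q$ \emph{good} if the translate of \eqref{eq:good} by $o_Q$ holds, and \emph{bad} otherwise.

Let $S$ be finite, $x\in Q$ and $y\notin\Lambda_b(o_Q)$. Apply \eqref{eq:SL} from $y$ with $A=S\setminus Q$. Then apply it in $S\setminus Q$, with $A=(S\setminus Q)\cap\Lambda_b(o_Q)$. We obtain
$$G_S(x,y)\le Cb^4\,G_{\Lambda_b(o_Q)}(a,u)\,G_{S\setminus Q}(x',y)$$
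for some $a$ adjacent to $Q$, some $u\in\Lambda_b(o_Q)$ and some neighbor $x'\notin\Lambda_b(o_Q)$ of $u$. For $c_1$ small, $Cb^4\le e^{\lambda b/4}$ and $\|u-a\|\ge b/2$. Hence
$$G_S(x,y)e^{\ell(y-x)}\le\exp\big(-\tfrac12\lambda b+4b\,\mathbf 1_{Q\text{ bad}}\big)\,G_{S\setminus Q}(x',y)e^{\ell(y-x')}.$$
Start from $x=0$, and iterate until $y$ is within $b$ of the marked vertex of the current cell. If $G_S(0,y)>0$, the cells used are distinct, since each of them is removed from $S$. They form a \emph{chain}: a sequence of distinct cells, starting from the cell of $0$, whose consecutive marked vertices are within $2b$ of each other. This chain has $k\ge\|y\|/(2b)-1$ cells. If at most $\lambda k/16$ of them are bad, then $G_S(0,y)e^{\ell(y)}\le e^{2b-\lambda bk/4}$.

It remains to show that the probability that some chain of $k$ cells has more than $\lambda k/16$ bad cells decays exponentially in $k$. Put $m:=\lceil\lambda^{-3}\rceil$, let $k\ge m$, and divide the chain into runs of at most $m$ consecutive cells. Locating each run on a grid of mesh $mb$, we see that the chain lies in one of at most $C^{k/m}$ deterministic families, each containing at most $Ck\lambda^{-5}$ cells. Among more than $\lambda k/16$ bad cells, one can find $i:=\lceil c\lambda^3k\rceil$ cells whose boxes $\Lambda_b(o_Q)$ are disjoint. The probability is thus at most
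$$C^{k/m}\Big(\frac{eCk\lambda^{-5}}{i}\Big)^i(c_1\lambda^8)^i\le(C'c_1)^i\le e^{-i}$$
for $c_1$ small. Summing over $k\ge\|y\|/(2b)-1$ concludes the proof.
\end{proof}

\begin{lemma}[Cutting]\label{lem:cut}
Let $S$ be finite and $G_S(x,y)>0$. Let $I_1<\dots<I_k$ be closed intervals contained in $(t(x),t(y))$, of lengths at least $\kappa$, separated by gaps larger than $\kappa$. There are crossings $(u_i,v_i)$ of $P_i:=S\cap\{t\in I_i\}$ such that, with $v_0:=x$ and $u_{k+1}:=y$,
$$D_S(x,y)\ge\sum_{i=1}^kD_{P_i}(u_i,v_i)+\sum_{i=0}^kD(v_i,u_{i+1})-Ck\log|S|.$$
\end{lemma}

\begin{proof}
Apply \eqref{eq:SL} from $x$ with $A=S\cap\{t\le\max I_1\}$, and keep the largest term $G_A(x,v_1)G_S(v_1',y)$. Then $v_1\in P_1$. Apply \eqref{eq:SL} to $G_A(v_1,x)$ with $P_1\subset A$. This gives
$$G_S(x,y)\le(4|S|)^2\,G(x,u_1')\,G_{P_1}(u_1,v_1)\,G_S(v_1',y),$$
where $(u_1,v_1)$ is a crossing of $P_1$, $u_1'\sim u_1$ and $v_1'\sim v_1$. Since $t(v_1')<\min I_2$, we may continue from $v_1'$. At the end, replace each primed vertex by its unprimed neighbor, at the cost of a factor $e^\beta$.
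\end{proof}

We now prove the proposition. The constants $p_0$ and $p_1$ are chosen below. Assume that $\pi_n(L)\le p_0$, and that each rectangle $R$ of length $L$ and height $3n$ has a crossing with $D_R\le\eta n$ with probability less than $p_1$. Put
$$b:=n^{20},\qquad\Lambda:=\Lambda_b,\qquad\lambda:=\eta n/(80L).$$
We will show that for $n$ large, \eqref{eq:good} holds for $\ell=t$ with probability at least $1-e^{-c\sqrt n}$. Since $\lambda\ge cn^{-7}$, Lemma~\ref{lem:criterion} then gives $\tau(\xi)>t(\xi)=1$, which is absurd.

First, \eqref{eq:shape} and \eqref{eq:corner} show that Lemma~\ref{lem:criterion} applies to the four forms $\pm t/2$, $\pm z/2$, with parameter $1/8$ and a large fixed box. By a union bound, the event
$$\mathcal U:=\big\{T(x,y)\ge\tfrac12\|y-x\|-\sqrt n\ \text{ for all }x,y\in\Lambda\big\}$$
has probability at least $1-e^{-c\sqrt n}$. On $\mathcal U$,
\begin{equation}\label{eq:connector}
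D(x,y)\ge\tfrac12|z(y-x)|-t(y-x)-\sqrt n\qquad\text{for }x,y\in\Lambda.
\end{equation}

For $k,j\in\Z$ and $m\ge0$, let
$$I_k:=k(L+2\kappa)+[0,L],\qquad Z_{j,m}:=[(j-m)n,(j+m+1)n).$$
Fix $k$ and $j$ for the moment. Let $\nu_i$ be the maximal number of disjoint shortcuts for $Z_{i,2}$ contained in $I_k$, and put
$$N_m:=\sum_{|i-j|\le m}\nu_i,\qquad Y:=\sup_{m\ge1}(N_{m+1}-m+1).$$
Let $\mathcal H$ be the event that the rectangle $R=I_k\times Z_{j,1}$ has a crossing with $D_R\le\eta n$. Define
$$X_{k,j}:=\begin{cases}\eta&\text{if $Y=0$ and $\mathcal H$ does not occur,}\\-4\eps(Y+1)&\text{otherwise.}\end{cases}$$
This variable depends only on the weights in the slab $\{t\in I_k\}$.

\begin{lemma}\label{lem:slab}
On $\mathcal U$, for $n$ large, every crossing $(u,v)$ of $S:=\Lambda\cap\{t\in I_k\}$ with $z(u)\in Z_{j,0}$ satisfies
$$D_S(u,v)\ge nX_{k,j}+\tfrac18\big(|z(v-u)|-2n\big)_+-\sqrt n.$$
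\end{lemma}

\begin{proof}
Put $Q_m:=S\cap\{z\in Z_{j,m}\}$. We first show that
\begin{equation}\label{eq:Qm}
D_{Q_m}(x,y)\ge\tfrac14|z(y-x)|-2\eps n(N_m+1)\qquad\text{for all }x,y\in Q_m.
\end{equation}
A finite family of closed intervals with at most $\nu$ pairwise disjoint members can be pierced by $\nu$ points. Hence there is a set $\mathcal T$ of at most $N_m$ reals meeting every shortcut for $Z_{i,2}$ in $I_k$, for all $|i-j|\le m$. Let $P:=Q_m\cap\{t\in I\}$, where $I\subset I_k$ is a closed interval avoiding $\mathcal T$.

Let $|i-j|\le m$ and $A:=P\cap\{z\in Z_{i,2}\}$. We claim that
\begin{equation}\label{eq:window}
D_A(x,y)\ge\tfrac12|z(y-x)|-\eps n-C\sqrt n\qquad\text{for all }x,y\in A.
\end{equation}
If $t(y-x)<\kappa+2$, this follows from \eqref{eq:connector}. Otherwise, apply Lemma~\ref{lem:cut} with the largest interval with integer endpoints contained in $(t(x),t(y))$. This interval is not a shortcut for $Z_{i,2}$, and \eqref{eq:connector} bounds the two remaining terms.

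Let $\mu$ be the maximum of $\exp(-D_P(x,y)+\frac14|z(y-x)|)$ over $x,y\in P$. Given $x$, choose $i$ with $z(x)\in Z_{i,0}$ and apply \eqref{eq:SL} to $A\subset P$. An edge leaving $A$ in $P$ is at $z$-distance at least $2n-\kappa$ from $x$. So \eqref{eq:window} gives
$$\mu\le e^{\eps n+C\sqrt n}+4|\Lambda|\,e^{-n/2+\eps n+C\sqrt n}\mu,$$
and therefore $\mu\le2e^{\eps n+C\sqrt n}$.

Now let $x,y\in Q_m$. If $t(y)\le t(x)$, then \eqref{eq:Qm} follows from \eqref{eq:connector}. Otherwise, apply Lemma~\ref{lem:cut} with at most $N_m+1$ intervals that avoid $\mathcal T$ and cover $(t(x),t(y))$ up to a total length $C(N_m+1)$. The bound on $\mu$ and \eqref{eq:connector} yield \eqref{eq:Qm}.

Next, apply \eqref{eq:SL} to each pair $Q_m\subset Q_{m+1}$ and sum over $m$:
$$G_S(u,v)\le G_{Q_1}(u,v)+\sum_{m\ge1}\ \sum_{a\in Q_m,\ a'\in Q_{m+1}\setminus Q_m,\ a\sim a'}G_{Q_m}(u,a)\,G_{Q_{m+1}}(a',v).$$
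The first term vanishes unless $|z(v-u)|\le2n$. We have $D_{Q_1}(u,v)\ge nX_{k,j}$: if $\mathcal H$ fails this holds by definition, and otherwise it follows from \eqref{eq:Qm} and $N_1\le Y$. In each of the other terms, $|z(a'-u)|\ge mn$. By \eqref{eq:Qm} and $8\eps=1/8$,
\begin{align*}
D_{Q_m}(u,a)+D_{Q_{m+1}}(a',v)&\ge\tfrac18|z(v-u)|+8\eps mn-4\eps n(N_{m+1}+1)-C\\
&\ge\tfrac18|z(v-u)|+4\eps n(1-Y)-C.
\end{align*}
Finally, $4\eps(1-Y)\ge X_{k,j}$, and the number of terms is polynomial in $n$.
\end{proof}

We now choose the constants. Fix $\gamma$ so large that
$$\sum_{i\in\Z}e^{-\gamma(|i|-3)_+/8}\le8\qquad\text{and}\qquad16e^{-\gamma\eta/2}\le e^{-1}.$$
Explore $I_k\times Z_{i,2}$ from left to right, starting afresh each time a shortcut is completed. This shows that $\P[\nu_i\ge r]\le p_0^r$. Given $\rho\ge\log4$, we therefore have $\E e^{5\rho\nu_i}\le2$ for $p_0$ small. The variables $\nu_i$ with $i$ in a given class modulo $5$ are independent. H\"older's inequality gives $\E e^{\rho N_{m+1}}\le2^{(2m+3)/5}\le2^m$, and so $\P[Y\ge r]\le4e^{-\rho r}$ for $r\ge1$. Taking $\rho$ large, and then $p_0$ and $p_1$ small, we get
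$$\E e^{-\gamma X_{k,j}}\le e^{-\gamma\eta}+\E\big[e^{4\eps\gamma(Y+1)}\mathbf 1_{Y\ge1}\big]+p_1e^{4\eps\gamma}\le2e^{-\gamma\eta}.$$

For $K$ consecutive slabs $I_{k+1},\dots,I_{k+K}$ and integers $j_1,\dots,j_K$, put
$$\Sigma:=\sum_{i=1}^KX_{k+i,j_i}+\frac18\sum_{i=1}^{K-1}\big(|j_{i+1}-j_i|-3\big)_+.$$
Different slabs are independent. For fixed $k$, $K$ and $j_1$, Markov's inequality and a sum over $j_2,\dots,j_K$ give
$$\P[\Sigma\le\eta K/2\text{ for some }j_2,\dots,j_K]\le(16e^{-\gamma\eta/2})^K\le e^{-K}.$$
Hence, with probability at least $1-e^{-c\sqrt n}$, the event $\mathcal U$ occurs and $\Sigma>\eta K/2$ for all $K\ge b/(20L)$, all $|k|,|j_1|\le b$ and all $j_2,\dots,j_K$.

On this event, let $x,y\in\Lambda$ satisfy $\|y-x\|\ge b/2$. If $t(y-x)\le b/8$, then $\mathcal U$ gives $D_\Lambda(x,y)\ge b/10\ge\lambda b$. Otherwise, the number $K$ of intervals $I_k$ contained in $(t(x),t(y))$ is at least $b/(20L)\ge n^{12}/20$. Apply Lemma~\ref{lem:cut} to these intervals, and define $j_i$ by $z(u_i)\in Z_{j_i,0}$. Lemma~\ref{lem:slab} and \eqref{eq:connector} give
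$$D_\Lambda(x,y)\ge n\Sigma-CK\sqrt n-3L\ge\eta nK/4\ge\lambda b.$$
This is \eqref{eq:good} for $\ell=t$, and the proposition follows. \qed

\remarks
\rem1 Lemma~\ref{lem:criterion} is a version of the renormalization of Grimmett and Kesten \cite{GK84}. Counting chains on a coarser grid comes from the theory of greedy lattice animals \cite{Mar02}. It makes the condition polynomial in $\lambda$, which we need because $\lambda$ tends to $0$.
\rem2 The corner is used through the term $|z|$ in \eqref{eq:corner}. In a direction of differentiability, moving sideways by $n$ over a length much larger than $n$ costs only $o(n)$ at the level of $\tau$.

\section{Proof of Proposition~\ref{prop:anti}}\label{sec:anti}

We may assume that $x\ne y$ and that $x$ and $y$ are connected in $S$. Let $E$ be the edge set of $S$, and write $g:=\log G_S(x,y)$ and $\partial_e:=\partial/\partial\theta_e$. We first prove the deterministic inequality
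\begin{equation}\label{eq:hamming}
\sum_{e\in E}\partial_eg\ge\frac{-g-\log2}{2\big(\beta+\log(|E|+1)\big)}.
\end{equation}
By continuity we may assume that all weights are smaller than $1$. We have $G_S(x,y)=\phi[\mathcal C]$, where $\mathcal C:=\{x\leftrightarrow y\}$ and $\phi$ is the random-cluster measure on $S$ \cite{Gri06}, given by
$$\phi[\omega]\propto2^{k(\omega)}\prod_{e\in E}\Big(\frac{2\theta_e}{1-\theta_e}\Big)^{\omega_e}.$$
Here $k(\omega)$ is the number of clusters. Let $|\omega|$ be the number of open edges, and let $H(\omega)$ be the least number of edges that must be opened for $\mathcal C$ to occur. The function $|\omega|+H$ is increasing and $H=0$ on $\mathcal C$. The FKG inequality therefore gives
$$\sum_e\partial_eg\ge\sum_e\theta_e(1-\theta_e)\partial_eg=\phi\big[|\omega|\,\big|\,\mathcal C\big]-\phi\big[|\omega|\big]\ge\phi[H].$$
With $\phi$-probability at least $1/2$, we have $H\le m:=\lfloor2\phi[H]\rfloor$. Opening an edge multiplies the weight of a configuration by at least $e^{-\beta}$. Each configuration is obtained from at most $(|E|+1)^m$ configurations by opening at most $m$ edges. Hence $\phi[\mathcal C]\ge\frac12(e^\beta(|E|+1))^{-m}$, and \eqref{eq:hamming} follows.

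As a function of a single weight $\theta_e\in[e^{-\beta},1]$, the two-point function is a ratio of two affine functions with nonnegative coefficients. Thus, as $\theta_e$ varies, $g$ changes by at most $\beta$ and $\partial_eg$ changes by a factor at most $e^{2\beta}$. Let $\mathcal E:=\{|g+h|\le n\}$, and let $\Phi$ be the projection of $g$ onto the interval $[-h-n-\beta,-h+n+\beta]$. Let $\Phi^e$ be obtained by replacing $\theta_e$ with an independent copy $\theta_e'$. Since $\Phi$ is increasing in the weights,
$$\mathrm{Cov}(\Phi,\theta_e)=\tfrac12\E\big[(\Phi-\Phi^e)(\theta_e-\theta_e')\big]\ge\tfrac12e^{-2\beta}\,\mathrm{Var}(\theta_e)\,\E[\mathbf 1_{\mathcal E}\,\partial_eg].$$
By the Cauchy--Schwarz inequality, the sum over $e$ of the left-hand side is at most $(n+\beta)\sqrt{|E|}$. On $\mathcal E$, we have $-g-\log2\ge h/2$. Since $\mathrm{Var}(\theta_e)>0$, summing over $e$ and using \eqref{eq:hamming} gives the result. \qed

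\remarks
\rem1 The bound of the derivative by the Hamming distance is due to Grimmett and Piza \cite{GP97}, see also \cite[Section~4]{DRT16}. The covariance computation is in the spirit of the fluctuation bounds of \cite{WA90,NP95}.
\rem2 This is the only place where we use that the weights are not constant.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

By Proposition~\ref{prop:nogain}, $\pi_n(n)\le p_0$ for $n$ large. Let $L$ be the largest integer in $[n,n^8]$ with $\pi_n(L)\le p_0$, and let $R_0$ be the rectangle given by Proposition~\ref{prop:confine}. We distinguish two cases.

\paragraph{Case 1: $L=n^8$.} By Propositions~\ref{prop:nogain} and~\ref{prop:confine}, with probability at least $p_1/2$ some crossing of $R_0$ satisfies $|D_{R_0}(x,y)|\le n$. There are at most $Cn^2$ crossings. By Proposition~\ref{prop:anti} with $h=t(y-x)\ge L-2\kappa$, each of them satisfies this inequality with probability at most $Cn^{-5/2}\log n$. This is impossible for $n$ large.

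\paragraph{Case 2: $L<n^8$.} We first show that nearly optimal crossings exist for all lengths up to $L+1$, from any prescribed starting point.

\begin{lemma}\label{lem:extend}
There exists $p_2>0$ such that the following holds for $n$ large, $x\in\Z^2$ and $r\in[0,L+1]$. Let
$$V:=[t(x)-\kappa,\,t(x)+r+10\kappa]\times[z(x)-4n,\,z(x)+4n].$$
There is an event of probability at least $p_2$, depending only on the weights in $\{t>t(x)+3\kappa\}$, on which some $y\in V$ satisfies
$$|t(y-x)-r|\le10\kappa\qquad\text{and}\qquad D_V^\pm(x,y)\le9\eta n\ \text{ for both signs}.$$
\end{lemma}

\begin{proof}
If $r\le10\kappa$, take $y=x$. Otherwise, put $r':=\min\{r,L-5\kappa\}$ and write $R_0=[a,a+L]\times Z$. Consider the rectangles
$$P_1:=[a+2\kappa,a+r']\times Z,\qquad P_2:=[a+r'+2\kappa,a+L-2\kappa]\times Z.$$
Suppose that $R_0$ has a crossing with $D_{R_0}\le\eta n$. Lemma~\ref{lem:cut} and $T\ge0$ give crossings of $P_1$ and $P_2$ whose excesses add up to at most $\eta n+C\log n$. By Proposition~\ref{prop:nogain}, with probability $1-o(1)$ every crossing of $P_i$ satisfies $D_{P_i}(u,v)\ge|z(v-u)|-\eta n$, for $i=1,2$. So with probability at least $p_1/2$, the rectangle $P_1$ has a crossing with $D_{P_1}(u,v)\le3\eta n$ and $|z(v-u)|\le4\eta n$. Such a crossing has $D_{P_1}^\pm(u,v)\le7\eta n$.

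Divide $Z$ into a bounded number of intervals of length at most $\eta n/(\beta\kappa+2)$. For one of them, there is such a crossing with $z(u)$ in this interval with probability at least $p_2:=cp_1$. Translate $P_1$ by a lattice vector so that this interval comes within $\kappa$ of $z(x)$ and the left side has $t$-coordinate in $(t(x)+3\kappa,t(x)+6\kappa]$. The translate is contained in $V$. By \eqref{eq:griffiths} along a lattice path,
$$D_V^\pm(x,u)\le(\beta\kappa+2)\|u-x\|\le2\eta n$$
for all values of the weights. Take $y=v$.
\end{proof}

We call this event a \emph{forward extension} from $x$. The symmetry $x\mapsto-x$ gives a \emph{backward extension} to $x$. It depends only on the weights in $\{t<t(x)-3\kappa\}$, and provides $x_0$ with $|t(x-x_0)-r|\le10\kappa$ and $D^\pm_{V'}(x_0,x)\le9\eta n$, where $V'$ is the reflection of $V$ through $x$.

By maximality of $L$, there is a rectangle $R_1=[a,a+L+1]\times Z$ of height $5n$ such that $[a,a+L+1]$ contains a shortcut for $Z$ with probability larger than $p_0$. For one of the two signs, say $+$, the following event therefore has probability at least $p_0/2$: there are integers $s\le s'$ in $[a,a+L+1]$ and a crossing $(x,y)$ of $[s,s']\times Z$ with $D^+_{[s,s']\times Z}(x,y)\le-\eps n$. Let $\widehat R$ be obtained by enlarging $R_1$ by $10\kappa$ on the left and right, and by $4n$ above and below.

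On this event, choose $s$ maximal, and then $(s',x,y)$ first in a fixed order. The event that a given $(s,s',x,y)$ is chosen depends only on the weights in $\{t\ge s\}$. It is thus independent of the backward extension to $x$ with $r=t(x)-a$. For an integer $s'\in[a,a+L+1]$, let $\mathcal F_{s'}$ be the event that there are $x_0\in\widehat R$ and $y\in R_1$ with
$$t(x_0)\le a+10\kappa,\qquad s'-\kappa\le t(y)\le s',\qquad D^+_{\widehat R\cap\{t\le s'+\kappa\}}(x_0,y)\le(9\eta-\eps)n.$$
By the triangle inequality, some $\mathcal F_{s'}$ occurs with probability at least $p_0p_2/2$.

Now choose $s'$ minimal such that $\mathcal F_{s'}$ occurs, and then $(x_0,y)$ first in a fixed order. The event that a given $(s',x_0,y)$ is chosen depends only on the weights in $\{t\le s'+\kappa\}$. It is independent of the forward extension from $y$ with $r=a+L+1-t(y)$. Hence, with probability at least $p_0p_2^2/2$, there are vertices $x_0,y_1\in\widehat R$, within $20\kappa$ of its left and right sides respectively, such that
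$$D^+_{\widehat R}(x_0,y_1)\le(18\eta-\eps)n\le-\eps n/2.$$
Since $\widehat R$ has height $13n$, this contradicts Proposition~\ref{prop:nogain} for $n$ large.

\medbreak Both cases are impossible, so $\tau$ is differentiable at $\xi$. \qed

\remarks
\rem1 Case 2 follows the proof of Ottaviani's maximal inequality, used once in each direction: a gain between two random positions is turned into a gain between two deterministic ones.

\section{Proof of Theorem~\ref{thm:wulff}}\label{sec:dual}

We check that $\tau_\beta=\tau$. Let $\mathbf u^\perp$ be the image of $\mathbf u$ by the rotation of angle $\pi/2$. Expand $Z_N^+$ and $Z_N^\pm$ in contours. Up to a factor bounded uniformly in $N$, the ratio $Z_N^\pm/Z_N^+$ is the two-point function, on the dual graph of the square, of two vertices $a_N$ and $b_N$. These lie within a bounded distance of $-\frac N2\mathbf u^\perp$ and $\frac N2\mathbf u^\perp$. This two-point function is at most $G(a_N,b_N)$, so $\tau_\beta(\mathbf u)\ge\tau(\mathbf u^\perp)$ by \eqref{eq:shape}.

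For the converse, fix $m$ and a large box $S$ centered at the origin. Choose vertices $x_i$ within a bounded distance of the segment $[a_N,b_N]$, at intervals of length $m$. Omit those near the ends for which $x_i+S$ does not fit in the dual graph. By \eqref{eq:griffiths},
$$-\log(Z_N^\pm/Z_N^+)\le\sum_i-\log G_{x_i+S}(x_i,x_{i+1})+C(m,S).$$
The variables $-\frac1N\log(Z_N^\pm/Z_N^+)$ are bounded, so they converge in mean. Take expectations, divide by $N$, and let $N\to\infty$ and then $S\uparrow\Z^2$. We find
$$\tau_\beta(\mathbf u)\le\frac1m\max\big\{\E T(0,x):|x-m\mathbf u^\perp|\le C\big\}.$$
Letting $m\to\infty$ gives $\tau_\beta(\mathbf u)\le\tau(\mathbf u^\perp)$. Finally, $\tau(\mathbf u^\perp)=\tau(\mathbf u)$ by symmetry.

By Theorem~\ref{thm:main}, the convex function $\tau_\beta$ is differentiable, hence continuously differentiable, on $\R^2\setminus\{0\}$. The face of $\mathcal W_\beta$ with outer normal $\mathbf u$ is the subdifferential of $\tau_\beta$ at $\mathbf u$. It is therefore a single point. \qed

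\remarks
\rem1 For constant couplings, the identity $\tau_\beta=\tau$ goes back to \cite{BLP80}.
\rem2 We do not prove that $\mathcal W_\beta$ has no corners, which amounts to strict convexity of the norm $\tau_\beta$. Nor does the proof cover Potts models with three or more states, since it relies on \eqref{eq:SL}.

\end{document}
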